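\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\A}{{\mathbb A}}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\gm}{{\mathbb G}_m}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\KMW}{{\mathbf K}^{MW}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\Ht}{\widetilde{H}_2}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Tr}{\operatorname{Tr}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}

\title{\bf $\aone$-connected surfaces up to $\aone$-homotopy\\ over non-real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

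\begin{document}
\maketitle

\begin{abstract}
Let $k$ be a field of characteristic $0$ in which $-1$ is a sum of squares. We classify $\aone$-connected smooth proper surfaces over $k$ up to $\aone$-weak equivalence. The geometric Picard lattice with its Galois action is a complete invariant, as is the $\aone$-fundamental sheaf of groups, and every equivariant isometry comes from an $\aone$-weak equivalence. This extends the classification of Asok and Morel beyond algebraically closed fields, and it disproves two of their expectations. Over $\Q(i)$, one $\aone$-homotopy type contains infinitely many birational classes of surfaces, and there are $\aone$-weakly equivalent $k$-rational surfaces that are not $\aone$-$h$-cobordant.
\end{abstract}

\section{The classification problem over a non-closed field}

Asok and Morel \cite{AM} posed the problem of classifying smooth proper varieties up to $\aone$-weak equivalence, and treated rational surfaces over an algebraically closed field. Such a surface is determined up to $\aone$-weak equivalence, and up to $\aone$-$h$-cobordism, by its intersection form or by its $\aone$-fundamental group. In \cite[\S 5.5]{AM} they record two expectations. The first is that the $\aone$-fundamental group classifies $\aone$-connected surfaces up to $\aone$-$h$-cobordism over any field. The second is that $\aone$-weakly equivalent smooth proper varieties are birational.

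\subsubsection*{Classification}
A field is \emph{non-real} if $-1$ is a sum of squares in it. Totally imaginary number fields, $p$-adic fields and all extensions of ${\mathbb C}$ are examples. For a surface $X$ over $k$, write $\Lambda_X$ for $\Pic(X_{\bar k})$ with its intersection form and Galois action. Isometries between such lattices are always required to be equivariant.

\begin{thmintro}[See \S\ref{ss:proof}]\label{main}
Let $k$ be a non-real field of characteristic $0$, and let $X,Y$ be $\aone$-connected smooth proper surfaces over $k$. The following are equivalent.
\begin{itemize}
\item[i)] $X$ and $Y$ are $\aone$-weakly equivalent.
\item[ii)] The sheaves of groups $\pi_1^{\aone}(X)$ and $\pi_1^{\aone}(Y)$ are isomorphic.
\item[iii)] The lattices $\Lambda_X$ and $\Lambda_Y$ are isometric.
\end{itemize}
Moreover, every isometry $\Lambda_Y\to\Lambda_X$ is induced by an $\aone$-weak equivalence $X\to Y$.
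\end{thmintro}

This is an arithmetic counterpart of the Whitehead--Milnor classification of simply connected $4$-manifolds. It covers all stably $k$-rational surfaces, including those that are not $k$-rational. Neither expectation above survives.

\begin{thmintro}[See Propositions \ref{chatelet} and \ref{quintic}]\label{counter}
Let $k=\Q(i)$.
\begin{itemize}
\item[i)] The stably $k$-rational Ch\^atelet surfaces $y^2+3z^2=x^3-6cx-2-4c^3$, for $c=0,1,2,\dots$, are all $\aone$-weakly equivalent, and no two of them are $k$-birational.
\item[ii)] There are two $k$-rational smooth projective surfaces that are $\aone$-weakly equivalent but not $\aone$-$h$-cobordant.
\end{itemize}
\end{thmintro}

We do not obtain the classification over formally real fields or in positive characteristic. The obstacles are described at the end of \S\ref{s:examples}.

\subsubsection*{Earlier work and method}
The two equivalence relations were compared for $\PP^1$-bundles over $\PP^2$ by Asok, Kebekus and Wendt \cite{AKW}. We know of no earlier classification of $\aone$-connected surfaces over non-closed fields. By Theorem \ref{counter}, the method of \cite{AM}, which constructs $\aone$-$h$-cobordisms, cannot prove Theorem \ref{main}. The Whitehead theorem of Asok, Bachmann and Hopkins \cite{ABH} concerns nilpotent spaces, and our surfaces are not nilpotent in general.

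We build a homomorphism of fundamental groups by successive approximation, following the pattern of the classification of Demushkin groups \cite{La}. No completion is available, so the process has to terminate. Two results ensure this. First, over a non-real field the sections of a sheaf of groups that are $R$-equivalent to $1$ through a fixed curve form a nilpotent subgroup (\S\ref{ss:nil}). Second, a cancellation theorem for non-abelian sheaves (Theorem \ref{cancel}) shows that the errors lie in such a subgroup. That theorem is a non-abelian analogue of part of Levine's work on the slice filtration \cite{Le}. For abelian sheaves we rely on \cite{Le} and on Bachmann's stabilization theorem \cite{Ba,BY}.

\subsubsection*{Conventions and notation}
Throughout, $k$ is non-real of characteristic $0$. We write $L$ for a finite extension and $F$ for a finitely generated one. Valuations are divisorial. Sheaves, torsors and cohomology are taken in the Nisnevich topology, and sheaves are evaluated on essentially smooth schemes. A \emph{surface} is smooth, proper and geometrically connected.

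The words \emph{group} and \emph{subgroup} always mean strongly $\aone$-invariant sheaf of groups. We use the following facts from \cite{Mo}. Groups are unramified, and abelian groups are strictly $\aone$-invariant and have Gersten resolutions. For a pointed sheaf $B$ there is a free group ${\mathrm F}(B)=\pi_1^{\aone}(\Sigma B)$, and the sheaf $G^B$ of pointed maps $B\to G$ is a group. One has ${\mathrm F}(\gm^{\wedge 2})=\KMW_2$, and ${\mathrm F}(\gm)$ is an extension of $\gm$ by $\KMW_2$. These constructions commute with field extension.

The contraction $G_{-n}$ is $G^{\gm^{\wedge n}}$, and we write its sections as functions $w(c_1,\dots,c_n)$ of $n$ units. For $w\in G_{-2}$, the value $w(a,b)$ depends only on the symbol $[a][b]\in\KMW_2$. A \emph{constant of weight $n$} is an element of some $G_{-n}(L)$, regarded as a map $\Spec L_+\wedge\gm^{\wedge n}\to G$.

\section{Torsors and quotients}
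In this section we show that groups have quotients, and we describe the obstruction to lifting a torsor on a surface.

\subsection{Residues}
Let $O$ be a henselian discrete valuation ring with uniformizer $\pi$ and coefficient field $\kappa$. By homotopy purity \cite[\S 2.3]{Mo}, the map $u\mapsto u(\pi)$ is a bijection $G_{-1}(\kappa)\to G(\Frac O)/G(O)$. Its inverse is the \emph{residue} $\partial$. More generally, a section regular off a smooth divisor $D=\{\pi=0\}$ has a residue in $G_{-1}(D)$. Residues commute with transversal pullback, and $\partial(u(\pi)g)=u|_D$ if $u$ and $g$ are regular. It follows that a section of $G$ lying generically in a subgroup lies in that subgroup.

For a finite reduced subscheme $Z\subset\aone_F\setminus 0$, purity gives the \emph{Milnor bijection}
\[
\partial\colon \{g\in G(\aone_F\setminus Z): g(0)=1\}\longrightarrow G_{-1}(Z).
\]
A torsor on an open subscheme of $\aone_F$ extends to $\aone_F$, and so is trivial.

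The next lemma is an instance of Gabber's presentation argument.

\begin{lem}\label{weier}
Let $\Sigma$ be the henselization of a smooth scheme at a point $z$ of codimension $d\geq 2$.
\begin{itemize}
\item[i)] If $d=2$ and $s$ is a regular parameter, every $G$-torsor on $\Sigma\setminus\{s=0\}$ is trivial.
\item[ii)] If $N\subset G$ is a subgroup, an $N$-torsor on $\Sigma\setminus z$ is trivial as soon as the induced $G$-torsor is. Hence sections of $G/N$ extend across closed subsets of codimension $\geq 2$.
\end{itemize}
\end{lem}

\begin{proof}
The torsor is trivial off a divisor $D$, which in (i) we take not to contain $\{s=0\}$. Present $\Sigma$ as the henselization of $\aone_B$ at the origin, where $(B,b)$ is henselian local and $D$ meets the fiber over $b$ only in $z$. In (i), take $s$ as the coordinate on $B$. Then $D$ is finite over $B$, is closed in $\aone_B$, and misses the section $t=1$. Glue with the trivial torsor on $\aone_B\setminus D$. This extends our torsor to $\aone_{B\setminus b}$ in (i), and to $\aone_B\setminus z$ in (ii). Over $\aone_{B\setminus b}$ it is constant and trivial along $t=1$, hence trivial. This proves (i).

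In (ii), the torsor is now given by a transition function $n\in N(\aone_{B\setminus b}\setminus D)$ with $n(1)=1$. The induced $G$-torsor extends to $\aone_B$, so it is trivial. Thus $n=g_1g_2$ with $g_1\in G(B\setminus b)$ and $g_2\in G(\aone_B\setminus D)$. Setting $t=1$ shows that $g_1$ extends to $B$. So $n$ extends to $\aone_B\setminus D$, and the torsor is trivial.
\end{proof}

\subsection{Quotients and lifting}
The following statement appears in \cite{CH}, with a proof in which a gap was found \cite[\S1]{ABH}. Wittich \cite{Wi} has proved the part about kernels and images. We also need quotients, so we give a proof.

\begin{prop}
The quotient of a group by a normal subgroup is a group. So are the kernel and the image of a homomorphism of groups.
\end{prop}

\begin{proof}
By \cite[Lemma 2.7]{ABH}, a normal subsheaf $N$ of a group $G$ is a group if and only if $Q=G/N$ is $\aone$-invariant. This handles kernels, and images are quotients by kernels.

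Let $N$ be a normal subgroup and $P$ a $Q$-torsor on $U\times\aone$. It suffices to show, locally on $U$, that a trivialization of $P$ along $U\times 0$ extends to $U\times\aone$, since such an extension is unique. Over the generic point of $U$, the torsor $P$ lives on a curve. It therefore lifts to $G$, by lifting its gluing data at finitely many points, and is trivial. Let $\sigma$ be the resulting generic extension.

Let $y\in U$ have codimension $1$, with residue field $\kappa$ and local equation $\pi$. Along $\pi=0$, the section $\sigma$ has a residue in $(G_{-1}/N_{-1})(\kappa(t))$. By Lemma \ref{weier}(i), near each closed point of $\aone_\kappa$ the section $\sigma$ differs from a local trivialization by a section of $G$ regular off $\pi=0$. So the residue is a section over $\aone_\kappa$ of the $\aone$-invariant sheaf $G_{-1}/N_{-1}$. It is trivial at $0$, hence trivial. Thus $\sigma$ extends in codimension $1$, and everywhere by Lemma \ref{weier}(ii).
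\end{proof}

The subgroup \emph{generated} by a pointed map $B\to G$ is the image of ${\mathrm F}(B)$. Inclusions of subgroups, and surjectivity of homomorphisms, can be tested on fields. In particular $G\mapsto G^V$ is exact for every pointed open $V\subset\aone$, and contraction is exact.

If two families of sections commute, so do the subgroups they generate. Indeed, conjugation by a section over $F$ is an endomorphism of $G_F$, so it fixes a subgroup once it fixes generators. We write $[K,K']$ for the subgroup generated by commutators. For normal $K$ and $K'$, it is normally generated by the commutators of generators. We use the same notation for $K$ acting on $K'$.

\begin{lem}\label{lift}
Let $X$ be a surface, $C\subset G$ a normal subgroup, and $P$ a $G/C$-torsor on $X$. There are finitely many constants of weight $2$ in $C$ such that $P$ lifts to $G/C'$ for every normal subgroup $C'\subset C$ of $G$ containing them.
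\end{lem}

\begin{proof}
Trivialize $P$ generically and lift its gluing data at the generic points of finitely many curves. This lifts $P$ to $G$ outside a finite set. Let $\Sigma$ be the henselization at one of the remaining points $z$, with parameters $s,t$. By Lemma \ref{weier}(i), the lift is given on $\Sigma\setminus z$ by a transition function $g$ regular off $st=0$.

Write the residue of $g$ along $s=0$ as $x\cdot w(\,\cdot\,,t)$, with $x$ regular at $z$ and $w\in G_{-2}(\kappa(z))$. Extend $x$ to $\Sigma$. Then $g=x(s)\,w(s,t)\,g'$ with $g'$ regular off $t=0$, so we may take $g=w(s,t)$. Taking residues along $s=0$ shows that this torsor is trivial if and only if $w=1$. The same holds in any quotient of $G$. Hence $w$ lies in $C$, and the lift extends over $z$ modulo any $C'$ containing $w$. The extension lifts $P$, because sections extend across $z$.
\end{proof}

\section{Nilpotence and weights}
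In this section we construct nilpotent normal subgroups of an arbitrary group. We then show that they contain the low-weight constants of any subgroup generated in high weight.

\subsection{The subgroups $\p G$}\label{ss:nil}
Fix $V=\aone\setminus Z$, where $Z$ is finite and $0,1\in V$, and point $V$ by $0$. Let $\p G$ be the image of the homomorphism $G^V\to G$ given by evaluation at $1$. It is a normal subgroup, and it grows with $Z$. By exactness, $\p^jG$ is the image of $G^{V^{\wedge j}}$. For normal subgroups $K,K'$ we clearly have $[\p K,K']\subset\p[K,K']$.

\begin{lem}\label{nil}
There is an $m$, depending only on $V$, such that every pointed map $f\colon V^{\wedge m}\to G$ is trivial on the diagonal. Consequently $G^V$ and $G_{-1}$ are nilpotent, and $\p^mG=1$.
\end{lem}

\begin{proof}
First take $\gm$ in place of $V$. In $K_2^{MW}=K_2^M\times_{I^2/I^3}I^2$ one has
\[
[t][t]=[-1][t],\qquad [-1][-1]=[-1][-a^2],\qquad [a][b]=[a+b][-b/a].
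\]
These identities may be applied to any two arguments of $f$. Write $-1=a_1^2+\dots+a_r^2$ with $r$ minimal, and let $m=r+2$. Then
\[
f(t,\dots,t)=f(-1,\dots,-1,t)=f(-1,-a_1^2,\dots,-a_r^2,t).
\]
Repeated use of the third identity turns one argument into $-\sum a_i^2=1$. So this value is trivial.

In general we induct on $\deg Z$, over all fields at once. It suffices to kill the residue at each $x\in Z$, so we may extend scalars and assume that $x$ is rational. Then $V=V_1\cap V_2$, where $V_1=\aone\setminus x\cong\gm$ and $V_2=V\cup x$. By the Milnor bijection, $G^V=G^{V_1}G^{V_2}$. Applying this to each variable in turn writes $f$ as a product of maps defined on smash products of $m$ copies of $V_1$ or $V_2$. For large $m$, each factor involves enough copies of $V_1$, or enough copies of $V_2$, to be trivial on the diagonal.

An $m$-fold commutator in $G^V$ is the diagonal of such an $f$. So is the section whose value at $1$ is $f(1,\dots,1)$. This gives the last assertion.
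\end{proof}

\begin{cor}\label{nak}
A subgroup of $G$ that surjects onto $G/\p G$ equals $G$. An endomorphism of $G$ that induces the identity on $G/\p G$ is an automorphism.
\end{cor}

\begin{proof}
The filtration by the $\p^jG$ is finite, and $\p^jG/\p^{j+1}G$ is naturally a quotient of $(G/\p G)^{V^{\wedge j}}$.
\end{proof}

\subsection{A cancellation theorem}
Let $G^{(n)}$ be the normal subgroup generated by the evaluation map $\gm^{\wedge n}\wedge G_{-n}\to G$. We say that $G$ is \emph{generated in weight $n$} if $G=G^{(n)}$. By exactness, $(G/G^{(n)})_{-n}=1$. If normal subgroups $K,K'$ are generated in weights $n,n'$, then $[K,K']$ is generated in weight $n+n'$.

Call $g\in G(F)$ \emph{$R$-trivial} if $g=\tilde g(1)$, where $\tilde g$ is a section over an open subscheme of $\aone_F$ containing $0$ and $1$, and $\tilde g(0)=1$.

\begin{lem}\label{Rtriv}
If $K$ is nilpotent and generated in weight $1$, every element of $K(F)$ is $R$-trivial.
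\end{lem}

\begin{proof}
Suppose that $K$ is abelian. Levine \cite{Le} computes the zeroth slice $s_0K$ at $F$ by evaluating $K$ on the semilocal simplices over $F$. In degree $0$, this says that $\pi_0(s_0K)(F)$ is $K(F)$ modulo $R$-trivial elements. This group vanishes, since $\pi_0f_1K\to K$ is onto. In general, the terms of the lower central series are generated in weight $1$, and $R$-trivial elements lift along surjections. So we conclude by induction.
\end{proof}

\begin{thm}\label{cancel}
Let $K$ be a group, and let $K'\subset K_{-1}$ be a subgroup that is generated in weight $1$ and contains $[K,K_{-1}]$. If $K$ is generated by the evaluation map $\gm\wedge K'\to K$, then $K'=K_{-1}$.
\end{thm}

\begin{proof}
For $u,u'\in K_{-1}$ we have $[u(t),u'(t)]=[u(-1),u'(t)]$, so $M=K_{-1}/K'$ is abelian. The projection from $K(\gm\times-)=K_{-1}\rtimes K$ to $M$ is a homomorphism, and we call its value the \emph{class} of a section. Residues, taken in $M$, are therefore homomorphisms. Call a section of $K$ \emph{good} at a valuation if its residue in $M$ vanishes. We will show that the sections that are good at all valuations form a subgroup.

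\medskip\noindent{\em Step 1. Sections $u(c)$ with $u\in K'(F)$ and $c\in F^*$ are good at every valuation.} We call these sections \emph{monomials}.

Let $w\in K'_{-1}(F)$, viewed as a homomorphism $\KMW_2\to K$. Any $\xi\in\KMW_2(\mathbb G_{m,F})$ is a constant plus a sum of terms $\pm[b][t]$ with $b\in F^*$. So $w(\xi)$ has class $0$. Since $K'$ is generated by the sections $w(b,\cdot\,)$, it follows that $u(ct^n)$ has class $0$ for all $u\in K'$, $c\in F^*$ and $n\in\Z$.

Now henselize at a valuation. Write $u=w(\pi,\cdot\,)u_0$ and $c=c_0\pi^n$, with $w\in K'_{-1}$, $u_0\in K'$ and $c_0$ all regular. The residue of $u(c)$ is the class of the reduction of $w(t,c_0t^n)u_0(c_0t^n)$, which is $0$.

A section good at a valuation is, after henselization, a monomial times a regular section. So goodness does not depend on the uniformizer, and it persists under extension of the valuation.

\medskip\noindent{\em Step 2. Crossings.} Let $\Sigma$ be henselian local of dimension $2$, with closed point $p$ and parameters $s,t$. Let $g$ be regular off $st=0$. Suppose that $g$ is good along $t=0$. Pull its residue $u\in K'$ back along a retraction $\Sigma\to\{t=0\}$. Then
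\[
g=u(t)\,g',\quad\text{with $g'$ regular off $s=0$.}\tag{a}
\]
In general, the residue of $g$ in $M$ along one branch is regular at $p$ if and only if the same holds along the other. To see this, divide by a section $x(t)$ or $x(s)$ with $x\in K_{-1}(\Sigma)$, and apply (a).

Call a rational section $h$ \emph{good at $p$} if it is good along all curves through $p$ and all exceptional curves over $p$. If $h$ is good at $p$ and generically regular along a smooth curve $C\ni p$, then
\[
h|_C\text{ is good at the point $p$ of $C$.}\tag{b}
\]
Indeed, after blowing up, $C$ meets the singular locus of $h$ at most in a transversal crossing with one exceptional curve.

\medskip\noindent{\em Step 3. If $g\in K(F(t))$ is good at all closed points of $\aone_F$, then it is good at $\infty$.}
We may assume that $g$ is regular at $0$ with $g(0)=1$. Let $u\in K'(Z)$ be its residue along its singular locus $Z$. By Lemmas \ref{nil} and \ref{Rtriv}, $u=\tilde u(1)$ for some $\tilde u\in K'(Z\times U)$ with $\tilde u(0)=1$. Here $U$ is open in a second affine line, with coordinate $s$. The Milnor bijection for $K^U$ gives $\tilde g\in K((\aone\setminus Z)\times U)$ with residue $\tilde u$, such that $\tilde g(t,0)=1$ and $\tilde g(t,1)=g$.

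Let $z\notin U$. By Step 2, the residue of $\tilde g$ in $M$ along $s=z$ is regular at the points of $Z$. It is therefore constant, and regular at $t=\infty$. By Step 2 again, the residue of $\tilde g$ along $t=\infty$ is regular at $s=z$. So this last residue is a section of $M$ over $\aone_F$. It vanishes at $s=0$, hence at $s=1$.

\medskip\noindent{\em Step 4. Let $\Sigma$ be as in Step 2, and let $D$ be a union of components of $\{st=0\}$. If $g$ is good along all curves not in $D$, then $g=g_1h$ with $g_1$ regular off $D$ and $h$ good at $p$.}

By (a), it suffices to find such a factorization with $g_1$ regular off $st=0$. We induct on the number of blow-ups needed to give the union of $D$ and the singular locus of $g$ simple normal crossings. If none is needed, we choose $s,t$ adapted to this union and take $g_1=g$.

Otherwise blow up $p$. Let $E$ be the exceptional curve, with coordinate $\lambda=t/s$. Let $D_1,D_2$ be the strict transforms of $\{s=0\}$ and $\{t=0\}$, meeting $E$ in $q_1,q_2$. By induction, at each $q\in E$ the section $g$ is a product of a section regular off $E\cup D_1\cup D_2$ and a section good at $q$. This remains true when we divide $g$ by monomials or by sections regular off $st=0$. By (a), it suffices to make $g$ good along $E$, $D_1$ and $D_2$ by such divisions.

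The residue of $g$ along $E$ is regular on $E\setminus\{q_1,q_2\}$, so it lifts to a section $\delta$ of $K_{-1}$ over this copy of $\gm$. Divide by $\delta(\lambda)(s)$, and then by a monomial, to make $g$ generically regular along $E$. By Step 2, the residue along $D_i$ is now regular at $q_i$. Lift it to $x_i\in K_{-1}(D_i)$, and pull $x_i$ back to $\Sigma$ by the coordinate retraction.

Divide by $x_1(s/t)$. Then $g$ is good along $D_1$, and hence good at every $q\neq q_2$. Choose $x_2$ afresh for this new $g$. By (b) and Step 3, $g|_E$ is good at $q_2$. Its residue there is $x_2(p)$, so $x_2(p)\in K'$. Therefore $x_2(t/s)$ is good along $D_1$, and it is regular along $E$. Dividing by it finishes the step.

\medskip\noindent{\em Step 5. Conclusion.} For connected $U$, let $H(U)\subset K(U)$ consist of the sections good at every valuation of $k(U)$. By (b), applied on a suitable birational model, this condition is preserved by restriction to a smooth divisor. So $H$ is a normal subsheaf of $K$, and sections of $K/H$ are determined generically.

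We claim that $K/H$ is $\aone$-invariant. It suffices to show that $\sigma(0)=\sigma(1)$ for every $F$ and every $\sigma\in(K/H)(\aone_F)$. Lift the generic value of $\sigma$ to $g\in K(F(t))$. Then $g$ is good at all closed points of $\aone_F$. After multiplying by monomials, we may assume that $g$ is regular at $0$ and $1$, where it represents $\sigma(0)$ and $\sigma(1)$.

Let $O$ be a valuation ring of $F$ with residue field $\kappa$. Apply Step 4 at the closed points of $\aone_O$, with $D$ the special fiber. It shows that the residue $\delta$ of $g$ along $D$ lies in $M(\aone_\kappa)$. By (b), the residue of $g(i)$ is $\delta(i)$ for $i=0,1$. As $\delta$ is constant, $g(0)^{-1}g(1)\in H(F)$. This proves the claim.

So $H$ is a subgroup, by \cite[Lemma 2.7]{ABH}. It contains the monomials, hence $H=K$. For $u\in K_{-1}(F)$, the section $u(t)$ is therefore good at $t=0$, which means that $u\in K'(F)$.
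\end{proof}

\begin{cor}\label{weights}
Let $K$ be a group, and let $N,N'$ be normal subgroups of a group.
\begin{itemize}
\item[i)] If $K$ is generated in weight $n\geq2$, then $K_{-1}$ is generated in weight $n-1$. If $K$ is abelian and generated by a family of sections $w\in K_{-n}$, with $n\geq 2$, then $K_{-1}$ is generated by the sections $w(c_1,\dots,c_{n-1},\cdot\,)$.
\item[ii)] If $N'$ is generated in weight $2$, then $[N,N']_{-1}=[N,N'_{-1}]$.
\item[iii)] If $K$ is generated in weight $n>j\geq 1$, every constant of weight $j$ in $K$ is $R$-trivial in $K_{-j}$. In particular, it lies in $\p K$ once $Z$ is large enough.
\end{itemize}
\end{cor}

\begin{proof}
For (i) and (ii), apply the theorem with $K'$ the subgroup that is claimed to be the whole contraction. In (i), the generators of $K$ act trivially on $K_{-1}/K'$, because their commutators with sections of $K_{-1}$ have weight $n$. In (ii), $K'$ is generated in weight $1$ by (i), and it contains the required commutators because $[N,N']\subset N\cap N'$. Part (iii) follows from (i) and Lemmas \ref{nil} and \ref{Rtriv}.
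\end{proof}

\begin{cor}\label{whitehead}
Let $G$ be generated by finitely many constants of weight $1$, and let $N$ be a normal subgroup generated in weight $2$. A subgroup of $G$ that surjects onto $G/N$ equals $G$. An endomorphism of $G$ that induces the identity on $G/N$ is an automorphism.
\end{cor}

\begin{proof}
Each generator differs from a constant of the subgroup, or from its image under the endomorphism, by a constant of weight $1$ in $N$. These finitely many constants lie in a single $\p G$. Apply Corollary \ref{nak}.
\end{proof}

\section{The fundamental group of an $\aone$-connected surface}
In this section $X$ is an $\aone$-connected surface with a base point in $X(k)$, and $G=\pi_1^{\aone}(X)$. We find generators for $G$, and we prove a form of Poincar\'e duality for $G$-modules.

\subsection{Generators}
By \cite[\S2.4]{AM}, $X$ is geometrically rational and $R$-trivial over every extension of $k$. In particular it is universally $CH_0$-trivial, so $\Lambda_X$ is a direct summand of a permutation module \cite{Gi}. The torus $S$ with character group $\Lambda_X$ is thus a direct factor of a quasi-trivial torus $R_{E/k}\gm$. The universal torsor gives a homomorphism $G\to S$, whose kernel we denote by $N$. We write $Q_L$ for the quadric $R_{L/k}\PP^1$, where $[L:k]=2$.

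\begin{lem}\label{sylow}
If the Galois group acts on $\Lambda_X$ through a $p$-group $\Gamma$, then $X$ is $k$-rational. For $p=2$, it is an iterated blow-up of $\PP^2$, of some $\F_n$, or of some $Q_L$.
\end{lem}

\begin{proof}
We may assume that $X$ is minimal. The module $\Lambda_X\otimes\Z_p$ is a summand of a permutation module over a $p$-group, so it is a permutation module. Since $\Lambda_X$ is unimodular, the absolute discriminant of $\Lambda_X^\Gamma$ is the index of $\Lambda_X^\Gamma$ in the coinvariants. This index is the product of the orbit lengths.

We use the classification in \cite{Is1}. Suppose $X$ is a del Pezzo surface of Picard rank $1$ and degree $d\leq7$. Then $K_X$ is primitive, so $d=10-d$. Thus $d=p=5$, and $X$ is $k$-rational. In degrees $8$ and $9$ we get $Q_L$ and $\PP^2$.

Suppose $X$ is a conic bundle with a singular fiber. Then $\Lambda_X^\Gamma$ is spanned by $K_X$ and the fiber class, so its absolute discriminant is $4$. The orbit lengths are $(2,2)$ or $(1,4)$, and $K_X^2$ is $6$ or $5$. Such conic bundles are not minimal. If there is no singular fiber, then $X=\F_n$.
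\end{proof}

The fundamental group of an $\aone$-connected smooth variety $U$ is generated in weight $1$. Indeed, a torsor under a group with trivial contraction is trivial, since any generic section of it extends. So $\pi_1^{\aone}(U)/\pi_1^{\aone}(U)^{(2)}$ is abelian. It corepresents $M\mapsto H^1(U,M)$ on abelian groups $M$ with $M_{-2}=0$.

Suppose that $U$ contains an open affine space, and that the divisors in the complement are rational over finite extensions $L_i$. For $M$ as above, the Gersten complex gives $H^1(U,M)=\prod M_{-1}(L_i)$. This applies to $R_{L/k}\PP^2$, whose fundamental group is $R_{L/k}\gm$. We conclude that
\[
{\mathrm F}(\Spec L_+\wedge\gm)/(\ )^{(2)}=R_{L/k}\gm,\qquad \pi_1^{\aone}(U)/(\ )^{(2)}\cong\textstyle\prod R_{L_i/k}\gm.\tag{c}
\]

The following lemma is a form of Dress induction.

\begin{lem}\label{dress}
Let $k_i/k$ be finite extensions whose degrees have greatest common divisor $1$. If a subgroup $H\subset K$ equals $K$ over each $k_i$, then $H_{-1}=K_{-1}$.
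\end{lem}

\begin{proof}
Consider the subgroup of ${\mathrm F}(\gm)$ generated by the maps $\Spec k_{i+}\wedge\gm\to\gm\to {\mathrm F}(\gm)$. By (c), its image in $\gm$ contains the norms from each $k_i$, and so is all of $\gm$. By Corollary \ref{whitehead}, the subgroup is ${\mathrm F}(\gm)$. An element of $K_{-1}(F)$ is a homomorphism ${\mathrm F}(\gm)_F\to K_F$. It sends these generators into $H$, so it lies in $H_{-1}(F)$.
\end{proof}

\begin{prop}\label{gen}
The group $G$ is generated by finitely many constants of weight $1$. The map $G\to S$ is surjective, and $N=G^{(2)}$.
\end{prop}

\begin{proof}
\noindent{\em Step 1. Iterated blow-ups of $\PP^2$.} We claim that every finite set of closed points lies in an open $U\cong\A^2$ with the following property: $X$ minus one rational point is obtained from $U$ by successively adjoining closed affine lines over finite extensions.

This is clear for $\PP^2$. Suppose we blow up a closed point $z$. Take a chart $U$ containing $z$ and the image of the finite set. A general linear coordinate $x$ embeds $z$ in $\aone$, with minimal polynomial $\phi$ say, and the strict transform of $\{\phi(x)=0\}$ misses the finite set. That strict transform is $\aone_{\kappa(z)}$, and its complement in ${\rm Bl}_zU$ is an affine plane. The claim follows.

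By (c), $G/G^{(2)}$ is a torus. Its geometric character group is $\Pic(X_{\bar k})$, so it is $S$.

By purity, a torsor trivial on one stage of the filtration is determined on the next stage by one constant of weight $1$. Hence finitely many such constants generate $G$ as a normal subgroup.

Next trivialize the universal $G$-torsor over $U$. Its residue along each boundary curve lies in some $G_{-1}(L(t))$. By the Milnor bijection, this residue lies in the subgroup generated by finitely many constants of weights $1$ and $2$. The torsor reduces to the subgroup generated by all these constants, first in codimension $1$, and then everywhere by Lemma \ref{weier}(ii). So these constants generate $G$.

Let $H$ be generated by all the constants of weight $1$ chosen so far. Modulo $G^{(3)}$, the subgroup $G^{(2)}$ is central and $HG^{(2)}=G$. So $H$ is normal modulo $G^{(3)}$, and $HG^{(3)}=G$. Each generator of weight $2$ thus lies in $H$ up to a constant of weight $2$ in $G^{(3)}$. Corollaries \ref{weights}(iii) and \ref{nak} give $H=G$.

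\medskip\noindent{\em Step 2. $k$-rational surfaces.} Choose a birational morphism $X'\to X$ with $X'$ as in Step 1. It is surjective on fundamental groups, because a reduction of structure group extends across points by Lemma \ref{weier}(ii). So we have surjections $S'\to G/G^{(2)}\to S$, where $S'$ is the torus of $X'$. By (c), the kernel of $S'\to S$ is generated by the constants of weight $1$ defined by the contracted curves. These constants die in $G$. Hence $G/G^{(2)}=S$.

\medskip\noindent{\em Step 3. The general case.} By Lemma \ref{sylow}, $X$ becomes $k_i$-rational over finite extensions $k_i$ whose degrees have greatest common divisor $1$. Both $G$ and $S$ are generated in weight $1$. By Lemma \ref{dress}, the generators found over the $k_i$ generate $G$, and $G\to S$ is surjective. The same lemma gives $(N/G^{(2)})_{-1}=1$. Finally, $N$ is the fundamental group of the universal torsor, so it is generated in weight $1$. Hence $N=G^{(2)}$.
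\end{proof}

\subsection{Duality}
Recall that a homotopy module $M_*$ is a sequence of abelian groups with isomorphisms $(M_{n+1})_{-1}\cong M_n$. Homotopy modules have transfers and are modules over $\KMW_*$. For a character $\omega$, we write $M_*(\omega)$ for $M_*$ with $g$ acting by $\langle\omega(g)\rangle$.

We use the following theorem of Bachmann \cite[\S4]{Ba}, which builds on \cite{BY,Le}. \emph{In characteristic $0$, $\PP^1$-stabilization induces an equivalence between the hearts of the categories of $2$-effective $S^1$-spectra and of $2$-effective $\PP^1$-spectra.}

Let $M$ be an abelian group generated in weight $2$. Apply this theorem to its $2$-effective cover $f_2M$. We find that $\pi_0f_2M$ is the term $M'_0$ of a homotopy module $M'_*$. The map $M'_0\to M$ is surjective, and its kernel has trivial second contraction. The construction is natural in maps $U_+\wedge M\to M$, so an action of a group on $M$ lifts to $M'_*$. By the Gersten resolution, $M'_{-j}\to M_{-j}$ induces an isomorphism on $H^2$ of any smooth scheme, also with twisted coefficients.

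\begin{prop}\label{dual}
Let $M$ be a $G$-module generated in weight $2$, and let $\omega\colon G\to\gm$ classify the canonical bundle.
\begin{itemize}
\item[i)] There is an equivariant surjection of homotopy modules $M'_*\to\overline M_*(\omega)$ such that the composite
\[
H^2(X_F,M'_n)\longrightarrow H^2(X_F,\overline M_n(\omega))\xrightarrow{\ \rm trace\ }\overline M_{n-2}(F)
\]
is bijective. Every class in $H^2(X_F,M'_n)$ is supported at the base point.
\item[ii)] The maps $H^2(X_F,[N,M]_{-j})\to H^2(X_F,M_{-j})$ vanish for all $j\geq0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\overline M_n$ be the sheaf associated with $U\mapsto H^2(U\times X,M'_{n+2})$. These sheaves form a homotopy module. Let $\widetilde X\to X$ be the universal $\aone$-covering. A map $U\to\widetilde X$ trivializes the coefficients and the canonical bundle along the graph of $U\to X$. By purity, classes supported on this graph define a map $\widetilde X\times M'_n\to\overline M_n$.

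As $\widetilde X$ is $\aone$-connected, this map is independent of its first variable. It therefore defines a morphism of homotopy modules $c\colon M'_*\to\overline M_*$. Changing the lift to $\widetilde X$ by $g\in G$ changes the two trivializations by $g$ and by $\omega(g)$. So $c(gm)=\langle\omega(g)\rangle c(m)$.

The group $H^2(X_F,M'_n)$ is generated by classes supported at closed points. Each such class is the transfer of a class supported at a rational point, which lies in the image of $c$. So $c$ is surjective. The composite in (i) sends the class $c(m)$ to $c(m)$, which proves (i).

For (ii), note that $N\subset\ker\omega$. So $[N,M'_0]$ maps to zero in $\overline M_0$, and by (i) its contractions map to zero in $H^2$. It surjects onto $[N,M]$, and $H^2(X_F,-)$ is right exact.
\end{proof}

\section{The $\aone$-homotopy classification}
In this section $X$ and $Y$ are $\aone$-connected surfaces, and we fix an isometry between $\Lambda_X$ and $\Lambda_Y$. We use it to identify their tori with a single torus $S$. The two canonical classes are characteristic vectors, so they define the same character $\omega$ of $S$ modulo squares.

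\subsection{Fundamental classes}
For a space $B$ with a line bundle $\omega$, let $\Ht(B,\omega)$ be the twisted Chow--Witt homology in dimension $2$. It is the $\KMW_*$-homology of the Thom space of $\omega$, and it equals $\widetilde{CH}{}^{d-2}(B,\omega_B\otimes\omega)$ if $B$ is smooth and proper of dimension $d$. There is a natural pairing
\[
H^2(B,M_0(\omega))\times\Ht(B,\omega)\to M_{-2}(k)
\]
for each homotopy module $M_*$. There is also a \emph{rank} map to $CH_2(B)$, whose kernel is killed by the hyperbolic form. The surfaces have fundamental classes $[X],[Y]\in\Ht(BS,\omega)$, defined up to units of $GW(k)$. Since $k$ is non-real, every element of rank $1$ in $GW(k)$ is a unit.

If $S=R_{E/k}\gm$, then $BS=R_{E/k}\PP^\infty$ is stratified by affine spaces over finite extensions. Let $B_i$ be the finite \'etale scheme of $i$-dimensional cells. As in \cite{MS}, the group $\Ht(BS,\omega)$ is the middle homology of
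\[
K_1^{MW}(B_3)\longrightarrow GW(B_2)\longrightarrow W(B_1).
\]
The corresponding differentials in Milnor $K$-theory vanish, as one sees over $\bar k$. So the first map lands in the fundamental ideal $I(B_2)$, and $CH_2(BS)$ injects into $CH_2(BS_{\bar k})$. This injectivity passes to direct factors of $S$.

The next lemma is a variant of Fasel's projective bundle theorem \cite{Fa}.

\begin{lem}\label{rank}
The rank is injective on $\Ht(BS,\omega)$ in the following cases:
\begin{itemize}
\item[i)] $S=S'\times\gm$, with $S'$ quasi-trivial and $\omega$ odd on $\gm$;
\item[ii)] $S$ is split.
\end{itemize}
\end{lem}

\begin{proof}
The cells of $\PP^\infty$ with an odd twist, and its positive-dimensional cells with an even twist, come in pairs joined by $\eta$. So in (i) the complex is filtered by cones of $\eta$ on the complex of $BS'$. In (ii) the same holds for the reduced part of each successive factor $\PP^\infty$.

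It therefore suffices to show that a cycle $(c,c')$ of rank $0$ in such a cone is a boundary. The differential is $\partial(c,c')=(\partial c+\eta c',-\partial c')$. Write $c=\eta b$ with $b\in K_1^{MW}$, and subtract $\partial(0,b)$. We obtain a cycle $(0,c'')$ with $c''\in I$. Then $\eta c''=0$ in the Witt group, so $c''=0$.
\end{proof}

\begin{prop}\label{fund}
The classes $[X]$ and $[Y]$ have the same rank. Over some finite extension of odd degree, they agree up to a unit.
\end{prop}

\begin{proof}
The group $CH_2(BS_{\bar k})$ is dual to ${\rm Sym}^2\Lambda_X$, and the rank of $[X]$ is the intersection form. This proves the first assertion.

After an extension of odd degree, the Galois group acts through a $2$-group $\Gamma$, and Lemma \ref{sylow} applies. Thus
\[
\Lambda_X=\Lambda_{X_0}\perp\textstyle\bigoplus_i\Z[E_i],
\]
where $X_0$ is $\PP^2$, $\F_n$ or $Q_L$, and each $E_i$ is an orbit of orthogonal exceptional classes. We identify characters with cocharacters by the form. If $\Lambda_X^\Gamma$ contains a vector of odd square, then $X_0$ is odd or some $E_i$ is a single class. Lemma \ref{rank}(i) then applies. So assume that $\Lambda_X^\Gamma$ is even.

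\medskip\noindent{\em Step 1. A blow-up formula.} Let $e_i\in E_i$ be defined over $L_i$. By Lemma \ref{rank}(i), a class in $\Ht(BS_{L_i},\omega)$ is determined by its rank. We claim that, up to a unit,
\[
[X]=[X_0]+\textstyle\sum_i\Tr_{L_i/k}\,\xi(e_i).\tag{d}
\]
Here $\xi(e_i)$ is the class whose rank is minus that of the plane $\PP^2\to BS_{L_i}$ defined by $e_i$. By uniqueness, $\xi(e_i)$ is fixed by units, and $\xi(-e_i)=\xi(e_i)$.

It suffices to treat one blow-up $X={\rm Bl}_zX_1$. Let $W={\rm Bl}_{z\times 0}(X_1\times\PP^1)$, with exceptional divisor $\mathcal E=\PP^2_{\kappa(z)}$. The torsor of $X_1$ and the divisor $\mathcal E$ define a map $W\to BS$ extending the given map on $X$. Off $\mathcal E$, the cycles $X$ and $X_1\times\infty$ are equivalent up to a unit. By localization, their difference comes from a class on $\mathcal E$, and this class has rank $-1$. This proves (d).

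\medskip\noindent{\em Step 2. Normalizing the isometry.} The orthogonal complement $R$ of $\Lambda_X^\Gamma$ is a sum of root lattices. There is one of type $A_{|E_i|-1}$ for each $i$, and a further $A_1$ if $X_0=Q_L$. The isometry matches these summands with those of $Y$.

It matches the summands coming from quadrics. Indeed, let $r$ span a summand $A_1$ on which $\Gamma$ acts through $\{1,\sigma\}={\rm Gal}(L/k)$, and consider the vectors $x$ defined over $L$ with $x-\sigma x=r$. These form a coset of $\Lambda_X^\Gamma$. They have even square if $r$ comes from $Q_L$, and odd square otherwise.

An isometry between root lattices of type $A$ is, up to sign, induced by a bijection of the standard bases. So there is an isometry $\alpha_0$ which agrees with the given one on $R$, and which maps $\Lambda_{X_0}$ to $\Lambda_{Y_0}$ and each $e_i$ to an exceptional class up to sign. On $\Lambda_{X_0}$, it is either an isometry of split hyperbolic planes or is induced by an automorphism of $Q_L$. By Lemma \ref{rank}(ii) and (d), $\alpha_0$ carries $[X]$ to $[Y]$ up to a unit. We may therefore assume that $X=Y$ and that the isometry $\alpha$ is the identity on $R$.

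\medskip\noindent{\em Step 3.} Now $\alpha=1+\beta$, where $\beta$ maps $\Lambda_X$ into $\Lambda_X^\Gamma$. Let $S_0\subset S$ be the split torus with cocharacter group $\Lambda_X^\Gamma$. The character $\omega$ is a square on $S_0$. The class $\alpha_*[X]-[X]$ is the image, under multiplication, of
\[
d=(1,\beta)_*[X]-(1,0)_*[X]\in\Ht(BS\times BS_0,\omega).
\]
The class $d$ lies in the summand that is reduced in the second factor. So it is represented on cells of bidimension $(1,1)$ and $(0,2)$.

Since $CH_1(BS)=CH_1(BS_0)$, we may subtract classes of maps $\PP^1\times\PP^1\to BS_0\times BS_0$ until the $(1,1)$-component has rank $0$. As in Lemma \ref{rank}, we then remove this component by a boundary. What remains lies on ${\rm pt}\times BS_0$.

Hence $\alpha_*[X]-[X]$ comes from $\Ht(BS_0,\omega)$. Its rank is zero in $CH_2(BS)$, and so in $CH_2(BS_0)$. It vanishes by Lemma \ref{rank}(ii).
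\end{proof}

\subsection{Realizing an isometry}
From now on $G=\pi_1^{\aone}(Y)$ and $N=\ker(G\to S)$.

\begin{prop}\label{map}
There is a map $X\to Y$ in the $\aone$-homotopy category that induces the given isometry.
\end{prop}

\begin{proof}
It suffices to lift the universal $S$-torsor on $X$ to a $G$-torsor. Indeed, the obstructions to lifting $X\to BG$ to $Y$ lie in the groups $H^{i+1}(X,\pi_i^{\aone}(Y))$ with $i\geq2$, which vanish \cite[Appendix B]{Mo}.

We make two remarks. First, a lift to $G/C$, where $C\subset N$, is a homomorphism $\pi_1^{\aone}(X)\to G/C$ over $S$. It is surjective by Proposition \ref{gen} and Corollary \ref{whitehead}. So Proposition \ref{dual}(ii) on $X$ applies to $G/C$-modules, with the present $N$.

Second, let $C'\subset C\subset D$ be normal subgroups of $G$, with $D/C'$ abelian. Suppose that $H^2(X,C/C')\to H^2(X,D/C')$ is zero for a given $G/C$-torsor. Then the induced $G/D$-torsor lifts to $G/C'$, because its obstruction lies in the image of this map.

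\medskip\noindent{\em Step 1. Lifting to $G/[N,N]$.} Let $M=N/[N,N]$, which is generated in weight $2$. The extension $G/[N,N]$ of $S$ has a class $\kappa\in H^2(BS,M)$. Its pullback to $Y$ vanishes, and its pullback to $X$ is our obstruction. The space $BS$ is a retract of $R_{E/k}\PP^\infty$, so $\kappa$ lifts uniquely to $M'_0$. Let $\bar\kappa\in H^2(BS,\overline M_0(\omega))$ be its image under the map of Proposition \ref{dual} for $X$.

The obstruction is then $o=\langle\bar\kappa,[X]\rangle\in\overline M_{-2}(k)$, while $\langle\bar\kappa,[Y]\rangle=0$. By Proposition \ref{fund}, $o$ is killed by the hyperbolic form and vanishes over an extension of odd degree. So it is also killed by a trace form of odd rank. These two forms generate the unit ideal, hence $o=0$.

\medskip\noindent{\em Step 2. Lifting to $G/C$, where $C=[N,N^{(3)}]$.} We have $C\subset[N,N]\subset N^{(3)}$. Put $M=N^{(3)}/C$ and $M_1=[N,N]/C$. We must show that $H^2(X,M_1)\to H^2(X,M)$ is zero. By Proposition \ref{dual}(i), it suffices to show that $(M_1)_{-2}\to\overline M_{-2}$ is zero.

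The group $M_1$ is generated by the sections $w(a,b,c,d)=[n(a,b),n'(c,d)]$, with $n,n'\in N_{-2}(F)$. By Corollary \ref{weights}(i), it suffices to show that each such $w$ dies in $\overline M_{-4}(F)=H^2(X_F,M_{-2})$.

Work over $F$, and let $A\subset N/C$ be generated by $M$ and $n'$. It is abelian, because $M$ is central in $N/C$ and $n'$ generates a quotient of $\KMW_2$. It is $G$-stable, because $[G,N]\subset N^{(3)}$. So $A$ is a $G/[N,N]$-module generated in weight $2$. As $w$ lies in $[N,A]$, it dies in $H^2(X_F,A_{-2})$ by Proposition \ref{dual}(ii). Finally, $(A/M)_{-3}=0$ gives $H^1(X_F,(A/M)_{-2})=0$. So $H^2(X_F,M_{-2})$ injects into $H^2(X_F,A_{-2})$.

\medskip\noindent{\em Step 3. Making the error nilpotent.} Lemma \ref{lift} provides finitely many constants $w$ of weight $2$ in $C$. The group $C$ is generated in weight $5$. By Corollary \ref{weights}(iii), we can choose $V=\aone\setminus Z$ so that each $w$ equals $\tilde w(1)$, with $\tilde w\in C_{-2}(V_L)$ and $\tilde w(0)=1$.

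Put $a(t)=1-1/t$. Let $J$ be the normal subgroup of $G$ generated by the sections $u(a(x))$, where $x\in Z$ and $u$ is a section of $(N^{(3)})_{-1}$ over an extension of $\kappa(x)$. Evaluation at $a(x)$ is a homomorphism. So $J$ is generated in weight $2$, by Corollary \ref{weights}(i). Also $J\subset\p N$, as one sees from the section $t\mapsto u(1-t/x)$. By Corollary \ref{weights}(ii), evaluation at $a(x)$ maps $C_{-1}$ into $[N,J]$.

We claim that each $w$ lies in $[N,J]$. Consider the section $\tilde w(t)(a(t),\cdot\,)$ of $(G/[N,J])_{-1}$ over $L(t)$. Its residue at a point $x$ of $Z$ is the residue of $\tilde w$ evaluated at $a(x)$, which is trivial. Its residues at $0$ and $\infty$ are trivial, because $\tilde w(0)=1$ and $a(\infty)=1$. So it is regular on $\PP^1\setminus 1$, and therefore constant. Its residue at $1$ is $w$, which proves the claim. Thus our torsor lifts to $G/[N,J]$.

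\medskip\noindent{\em Step 4. Iteration.} Put $C_j=\p^j[N,J]$, and suppose that we have a lift to $G/C_j$. Since $J\subset\p N$, we have
\[
[J,\p^jJ]\subset\p^j[J,J]\subset C_{j+1}.
\]
So $D=\p^jJ/C_{j+1}$ is a $G/J$-module. Let $M=J/[J,J]$. Evaluation at $(1,\dots,1)$ induces an equivariant map $M^{V^{\wedge j}}\to D$. This map carries $[N,M]^{V^{\wedge j}}$ onto $C_j/C_{j+1}$.

By the Milnor bijection, $H^2(X,M^{V^{\wedge j}})=H^2(X\times Z^j,M_{-j})$, and likewise for $[N,M]$. Proposition \ref{dual}(ii) and right exactness now show that $H^2(X,C_j/C_{j+1})\to H^2(X,D)$ is zero. So there is a lift to $G/C_{j+1}$. By Lemma \ref{nil}, $C_j=1$ for large $j$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{ss:proof}
Let $f\colon X\to Y$ and $g\colon Y\to X$ induce an isometry and its inverse. By Proposition \ref{gen} and Corollary \ref{whitehead}, the maps $fg$ and $gf$ induce automorphisms of the fundamental groups. So $f$ is an isomorphism on $\pi_1^{\aone}$.

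We claim that $f^*\colon H^2(Y,M)\to H^2(X,M)$ is injective for every $G$-module $M$. Since $f$ preserves the intersection form, $f_*[X]$ is an element of rank $1$ in $\Ht(Y,\omega_Y)=GW(k)$, hence a unit. For $M$ generated in weight $2$, the claim now follows from Proposition \ref{dual}(i) for $Y$. In general, apply this to $M^{(2)}$. The quotient $M/M^{(2)}$ has no $H^2$, and $f^*$ is bijective on its $H^1$, because $H^1$ depends only on the fundamental group. The long exact sequences give the claim.

The homotopy fiber of $f$ is connected, and its fundamental group $M$ is the cokernel of $f$ on $\pi_2^{\aone}$. Since $\dim Y=2$, the only obstruction to a section of $f$ lies in $H^2(Y,M)$. It pulls back to zero on $X$, so it vanishes. A section $s$ of $f$ again induces an isometry, so the same argument gives a section of $s$. Hence $s$ and $f$ are $\aone$-weak equivalences. With Proposition \ref{map}, this proves the last assertion of the theorem, and that (iii) implies (i).

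Clearly (i) implies (ii). Assume (ii). Over $\bar k$, the characters of $\pi_1^{\aone}(X)$ form the module $\Lambda_X$. The group $H^2(B\pi_1^{\aone}(X),{\mathbf K}_2^M)$ injects into $CH^2(X_{\bar k})=\Z$, and this injection is onto because cup products of characters generate $\Z$. So an isomorphism of fundamental groups gives an isometry or an anti-isometry of lattices.

By the Hodge index theorem, an anti-isometry can occur only in rank $2$. Both lattices contain invariant vectors of positive square, so the Galois action is then trivial. An indefinite unimodular lattice of rank $2$ is isometric to its negative. Thus (iii) holds in all cases. \qed

\section{Birational equivalence and $\aone$-$h$-cobordism}\label{s:examples}
In this section $k=\Q(i)$. We compare the classification with two other equivalence relations, and so prove Theorem \ref{counter}.

\subsection{Ch\^atelet surfaces}
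For an integer $c\geq0$, let $P_c=x^3-6cx-2-4c^3$. This is the minimal polynomial of $\theta+c\theta^2$, where $\theta^3=2$. Its discriminant is $-3$ times a square. Let $X_c\to\PP^1$ be the standard smooth conic bundle model of $y^2+3z^2=P_c(x)$.

\begin{prop}\label{chatelet}
The surfaces $X_c$ are $\aone$-connected and all $\aone$-weakly equivalent. No two of them are $k$-birational.
\end{prop}

\begin{proof}
They are stably $k$-rational by \cite[Th\'eor\`eme 1]{BCSS}, hence $\aone$-connected \cite[\S2.3]{AM}. The lattice of $X_c$ is generated by the two sections at infinity and the components of the four singular fibers, which lie over the roots of $P_c$ and over $\infty$. The intersection numbers of these curves do not depend on $c$. The Galois action on them depends only on the action on the conjugates of $\theta$ and on $\sqrt{-3}$. So Theorem \ref{main} applies.

Each $X_c$ is a relatively minimal conic bundle with $K^2=4$. Attach to such a bundle the $j$-invariant of the four points under its singular fibers. By \cite{Is2}, birational maps between these surfaces are composed of Sarkisov links, and only two kinds of link start from such a bundle.

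An elementary transformation preserves the four points. The other kind exchanges the two conic fibrations of a quartic del Pezzo surface. Geometrically, these fibrations present the surface as a double cover of $\PP^1\times\PP^1$ branched along a smooth curve of genus $1$. The singular fibers of each lie over the branch points of the corresponding projection of that curve. So both fibrations have the $j$-invariant of the curve.

Thus $j$ is a birational invariant. The values $j(X_c)=-13824c^3/(1-2c^3)^2$ are pairwise distinct.
\end{proof}

\subsection{Blow-ups of quintic del Pezzo surfaces}
Let $L,L'$ be distinct cyclic quintic extensions of $k$, and let $T$ be a cubic extension. Let $D_L$ be the quintic del Pezzo surface whose five conic classes are permuted like the embeddings of $L$. It is $k$-rational. Let $X$ be the blow-up of $D_L$ at two closed points with residue fields $L'$ and $T$. Define $Y$ in the same way, with $L$ and $L'$ exchanged.

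\begin{prop}\label{quintic}
The surfaces $X$ and $Y$ are $\aone$-weakly equivalent but not $\aone$-$h$-cobordant.
\end{prop}

\begin{proof}
For both surfaces, the invariant lattice $\Lambda_0$ has an orthogonal basis $h,e,f$ with squares $5,-5,-3$. Here $h$ is the anticanonical class of the quintic, and $e,f$ are the exceptional divisors of degrees $5$ and $3$. The canonical class is $K=-h+e+f$.

The orthogonal complement of $\Lambda_0$ is $A_4\oplus A_4\oplus A_2$, with Galois actions given by $L$, $L'$ and $T$. Let $\varpi_i,\varpi_i',\varpi_i''$ be the projections of the standard basis vectors to these three summands. Then $\Lambda_X$ and $\Lambda_Y$ are generated over $\Lambda_0$ by
\[
\tfrac{2}{5}h+\varpi_i,\ \ \tfrac15e+\varpi_i',\ \ \tfrac13f+\varpi_i''
\qquad\text{and}\qquad
\tfrac15e+\varpi_i,\ \ \tfrac25h+\varpi_i',\ \ \tfrac13f+\varpi_i''
\]
respectively. The reflection $s$ of $\Lambda_0$ in the vector $7h+6e+5f$, of square $-10$, is given by
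\[
s(h)=50h+42e+35f,\quad s(e)=-42h-35e-30f,\quad s(f)=-21h-18e-14f.
\]
So $s(2h)\equiv-e$ and $s(e)\equiv-2h$ modulo $5$, and $s(f)\equiv f$ modulo $3$. Hence $s\oplus(-1)\oplus(-1)\oplus1$ is an isometry $\Lambda_X\to\Lambda_Y$, and Theorem \ref{main} applies.

Recall that an $\aone$-$h$-cobordism is a proper surjection $W\to\aone$, with $W$ smooth, whose fibers over $0$ and $1$ are smooth and have inclusions into $W$ that are $\aone$-weak equivalences. Restriction from $\Pic(W_{\bar k})$ identifies the Picard groups of these two fibers. The identification preserves intersection numbers by flatness, and canonical classes by adjunction. So a chain of $\aone$-$h$-cobordisms gives an isometry $g\colon\Lambda_X\to\Lambda_Y$ with $g(K)=K$.

As $L\neq L'$, the map $g$ preserves each summand $A_4$, and it acts by $\pm1$ on each discriminant group. The generators above then force $g(e)\equiv\pm2h$ modulo $5\Lambda_0$.

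On the other hand, the primitive isotropic vectors of $K^\perp\subset\Lambda_0$ are $\pm v_1$ and $\pm v_2$, where $v_1=h-e$ and $v_2=4h-e-5f$. Since $v_1\cdot v_2=15\neq0$, we have $g(v_1+v_2)=\pm(v_1+v_2)$. But $v_1+v_2\equiv-2e$ modulo $5$. So $g(e)\equiv\pm e$, which is a contradiction.
\end{proof}

\subsubsection*{Extension: other fields}
Theorem \ref{counter} shows that $\aone$-$h$-cobordism cannot be added to the conditions of Theorem \ref{main}. We do not know whether those three conditions remain equivalent over all fields. Over ${\mathbb R}$, Lemma \ref{nil} and Corollary \ref{whitehead} fail: a self-map of $\PP^1$ of degree $2\langle1\rangle-\langle-1\rangle$ has rank $1$ but is not an equivalence. A proof for formally real fields would have to control the real realizations as well. In positive characteristic, one would need Bachmann's theorem in weight $2$ and a treatment of inseparable points in Theorem \ref{cancel}.

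\begin{footnotesize}
\begin{thebibliography}{BCSS}
\bibitem[ABH]{ABH} A. Asok, T. Bachmann and M. J. Hopkins, On the Whitehead theorem for nilpotent motivic spaces, Ann. K-Theory 10 (2025), 673--706.
\bibitem[AKW]{AKW} A. Asok, S. Kebekus and M. Wendt, Comparing $\aone$-$h$-cobordism and $\aone$-weak equivalence, Ann. Sc. Norm. Super. Pisa Cl. Sci. 17 (2017).
\bibitem[AM]{AM} A. Asok and F. Morel, Smooth varieties up to $\aone$-homotopy and algebraic $h$-cobordisms, Adv. Math. 227 (2011), 1990--2058; arXiv:0810.0324.
\bibitem[Ba]{Ba} T. Bachmann, The zeroth $\PP^1$-stable homotopy sheaf of a motivic space, J. Inst. Math. Jussieu 22 (2023); arXiv:2003.12021.
\bibitem[BY]{BY} T. Bachmann and M. Yakerson, Towards conservativity of $\gm$-stabilization, Geom. Topol. 24 (2020).
\bibitem[BCSS]{BCSS} A. Beauville, J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and P. Swinnerton-Dyer, Vari\'et\'es stablement rationnelles non rationnelles, Ann. of Math. 121 (1985), 283--318.
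\bibitem[CH]{CH} U. Choudhury and A. Hogadi, The Hurewicz map in motivic homotopy theory, Ann. K-Theory 7 (2022), 179--190.
\bibitem[Fa]{Fa} J. Fasel, The projective bundle theorem for ${\mathbf I}^j$-cohomology, J. K-Theory 11 (2013).
\bibitem[Gi]{Gi} S. Gille, Permutation modules and Chow motives of geometrically rational surfaces, with an appendix by J.-L. Colliot-Th\'el\`ene, J. Algebra 440 (2015).
\bibitem[Is1]{Is1} V. A. Iskovskikh, Minimal models of rational surfaces over arbitrary fields, Math. USSR Izv. 14 (1980).
\bibitem[Is2]{Is2} V. A. Iskovskikh, Factorization of birational maps of rational surfaces from the viewpoint of Mori theory, Russian Math. Surveys 51 (1996).
\bibitem[La]{La} J. Labute, Classification of Demushkin groups, Canad. J. Math. 19 (1967).
\bibitem[Le]{Le} M. Levine, The homotopy coniveau tower, J. Topol. 1 (2008).
\bibitem[Mo]{Mo} F. Morel, $\aone$-algebraic topology over a field, Lecture Notes in Math. 2052, Springer, 2012.
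\bibitem[MS]{MS} F. Morel and A. Sawant, Cellular $\aone$-homology and the motivic version of Matsumoto's theorem, Adv. Math. 434 (2023); arXiv:2007.14770.
\bibitem[Wi]{Wi} T. Wittich, The motivic Hurewicz map is finally epic, arXiv:2612.22232.
\end{thebibliography}
\end{footnotesize}
\end{document}
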